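\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand\bp{\begin{proof}}
\newcommand\ep{\end{proof}}
\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\B{{\mathcal B}}
\newcommand\HH{{\mathcal H}}
\newcommand\LL{{\mathcal L}}
\newcommand\OO{{\mathcal O}}
\newcommand\RR{{\mathcal R}}
\newcommand\U{{\mathcal U}}
\newcommand\XX{{\mathcal X}}
\newcommand\YY{{\mathcal Y}}
\newcommand\ZZ{{\mathcal Z}}
\newcommand\g{{\mathfrak g}}
\newcommand\kk{{\mathfrak k}}
\newcommand\lf{{\mathfrak l}}
\newcommand\m{{\mathfrak m}}
\newcommand\n{{\mathfrak n}}
\newcommand\s{{\mathfrak s}}
\newcommand\tE{\tilde E}
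\newcommand\tK{\tilde K}
\newcommand\eps{\varepsilon}
\newcommand\hot{\mathbin{\hat\otimes}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title[Ergodic actions of $q$-deformations]
{Classification of ergodic actions of $q$-deformations with
subexponential multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For $0<q<1$ and any simply connected semisimple compact Lie group $G$, we
determine the ergodic actions of $G_q$ whose multiplicities grow
subexponentially, or equivalently, obey the bound valid for compact groups. Up
to a twist by a bicharacter of the weight lattice, each of them is induced from
a finite dimensional representation of a coideal generated by a subgroup of the
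maximal torus and a quantum symmetric pair of a Levi subgroup. As an application
we show that $G_q$ has no ergodic actions on II$_1$ factors.
\end{abstract}

\maketitle

\section*{Introduction}

An action of a compact group on an operator algebra is ergodic if it fixes only
the scalars. H{\o}egh-Krohn, Landstad and St{\o}rmer~\cite{HLS} proved that the
algebra then has an invariant trace and that the multiplicity of every
irreducible representation is at most its dimension. Wassermann~\cite{Wa} began
the classification of such actions and carried it out for $SU(2)$. The actions
of full multiplicity correspond to $2$-cocycles on the dual of the group.

Now let $G_q$, $0<q<1$, be the Drinfeld--Jimbo deformation of a simply connected
semisimple compact Lie group. Its ergodic actions have finite
multiplicities~\cite{Bo}, but these may grow exponentially~\cite{BDRV}. For
$SU_q(2)$, Tomatsu~\cite{To} classified the actions on coideals, and De Commer
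and Yamashita~\cite{DY2} described all ergodic actions by weighted graphs. Their
description shows that the unrestricted problem is wild, whereas the classical
multiplicity bound leaves a short list of graphs of norm at most $2$. In higher
rank the results known to us prescribe the fusion rules in advance. Neshveyev
and Tuset~\cite{NT1} showed that symmetric invariant dual $2$-cocycles are
coboundaries. Neshveyev and Yamashita~\cite{NY} proved that all unitary dual
$2$-cocycles come from the maximal torus. Hoshino~\cite{Ho} studied the actions
having the fusion rules of the full flag manifold.

In this paper we assume only that the multiplicities grow subexponentially. This
covers the actions just mentioned, all coideals of $C(G_q)$, and every action
with the same multiplicities as some ergodic action of $G$. Our main result,
Theorem~\ref{thmMain}, says that all such actions arise from one construction.
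Its input is a subgroup of the weight lattice, a bicharacter, a Satake diagram
on a part of the Dynkin diagram, and an irreducible finite dimensional
$*$-representation of the corresponding coideal subalgebra of
Letzter~\cite{Le}. So the classification of real semisimple Lie algebras is
recovered from a growth condition. The theorem is a non-formal counterpart of
Karolinsky's classification of Poisson homogeneous spaces of $G$~\cite{Ka}.

The main difficulty is that an ergodic action need not have any points. We
overcome it in Theorem~\ref{thmTrace}: every extremal trace factors through a
matrix algebra over a noncommutative torus. The assumption $q\ne1$ is essential
here. We do not list the representations of Letzter's algebras, and we do not
determine when two sets of data give isomorphic actions.

\smallskip

The plan of the paper is the following. Section~\ref{sprelim} fixes notation,
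and Section~\ref{smain} states the main result.

In Section~\ref{sconc} we prove a dichotomy. An action with a trace is either
induced from a proper Levi subgroup, or all its multiplicity vectors have a
definite part of their mass near the lowest weight. The tools are the
generalized conditional expectation of Accardi and Cecchini~\cite{AC} and
Soibelman's representations of $C(G_q)$. In Section~\ref{strace} we deduce the
theorem on traces. For this we use Berezin type symbols, which were brought into
the study of $G_q$ in~\cite{INT}.

After a twist the action now has a finite dimensional representation. In
Section~\ref{sstab} we show that its stabilizer has enough elements of first
order, and in Section~\ref{ssatake} we extract a Satake diagram from them.
Section~\ref{sproof} completes the proof, and Section~\ref{sfactor} contains the
application to finite factors. An appendix supplies a lemma of Artin--Rees type.

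\section{Quantum groups and ergodic actions}\label{sprelim}

As we argue by induction over Levi subgroups, we let $G$ be any compact
connected Lie group with simply connected derived subgroup. Fix a maximal torus
$T$ with character lattice $P$, simple roots $\alpha_i$, $i\in\Pi$, spanning the
root lattice $Q$, and a Weyl invariant scalar product on $P\otimes\R$ that is
rational on $P$. Put $\lambda(i)=2(\lambda,\alpha_i)/(\alpha_i,\alpha_i)$.
Choose $\omega_i\in P$ with $\omega_i(j)=\delta_{ij}$, and put
$\varrho=\sum_i\omega_i$.

Fix $0<q<1$. Our conventions are those of~\cite{NT1,NT3}. Let $\OO=\C[G_q]$, and
let $\U=\prod_\lambda\End(V_\lambda)$ be its dual, with the product topology. It
contains $T_\C=\Hom(P,\C^*)$, in particular the elements
$K_\gamma\colon\mu\mapsto q^{(\gamma,\mu)}$ for $\gamma\in P\otimes\R$. It also
contains the generators $E_i$, $F_i$, $K_i=K_{\alpha_i}$ of $U_q\g$, with
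$$
\Delta(E_i)=E_i\otimes1+K_i\otimes E_i,\quad E_i^*=F_iK_i,\quad
[E_i,F_j]=\delta_{ij}\frac{K_i-K_i^{-1}}{q_i-q_i^{-1}},\quad
q_i=q^{(\alpha_i,\alpha_i)/2}.
$$
Modules over $G_q$ are finite dimensional and unitary. We fix a unit highest
weight vector $\xi_\lambda\in V_\lambda$, and a unit lowest weight vector
$\zeta_\lambda$, of weight $-\lambda$, in the conjugate module $\bar V_\lambda$.
Matrix coefficients are denoted by $c_{gf}(x)=(xf,g)$. In sums the letters
$e,f,g$ run through orthonormal bases of weight vectors.

Let $\rho=K_{-\gamma}$, where $\gamma$ is the sum of the positive roots, and let
$\rho_f$ be its eigenvalue on $f$. On an irreducible module its smallest
eigenvalue is simple and belongs to the lowest weight. For such a module, with
$d=\Tr\rho$, the Haar state $h$ satisfies
\begin{equation}\label{eorth}
h(c_{gf}^*c_{g'f'})=\delta_{gg'}\delta_{ff'}\rho_g^{-1}/d,\qquad
h(c_{gf}c_{g'f'}^*)=\delta_{gg'}\delta_{ff'}\rho_f/d.
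\end{equation}
Its modular group is $\sigma_t(c_{gf})=(\rho_g\rho_f)^{it}c_{gf}$. The
$R$-matrix maps $f\otimes f'$ to $q^{(\wt f,\wt f')}f\otimes f'$ plus terms in
which $F_i$'s are applied to $f$ and $E_i$'s to $f'$. We have $\RR^*=\RR_{21}$
and
\begin{equation}\label{ecomm}
c_{g'f'}c_{gf}=c_{\RR_{21}(g\otimes g'),\,\RR^{-1}(f\otimes f')}.
\end{equation}

For $J\subset\Pi$ let $L_J\supset T$ be the quantum Levi subgroup with simple
roots $J$. Denote by $\U_J\subset\U$ the closed algebra generated by $T$ and
$E_i,F_i$, $i\in J$, by $\m_J\subset\OO$ its annihilator, and by $\Hom_J$ the
spaces of $\U_J$-linear maps. Put $\lambda_J=\sum_{i\notin J}\omega_i$, and let
$p_J\in\End_J(\bar V_{\lambda_J})$ be the projection onto
$\C\zeta_{\lambda_J}$.

\begin{lemma}\label{lLevi}
Every weight vector is the image under a morphism of some
$\zeta_\mu\otimes\xi_\lambda$, and also of some $\xi_\lambda\otimes\zeta_\mu$.
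For an $L_J$-invariant vector one can take $\lambda=\mu=n\lambda_J$ with $n$
large. Every $L_J$-morphism between $G_q$-modules is a composition of
$G_q$-morphisms and operators $1\otimes p_J\otimes1$.
\end{lemma}

\bp A vector $v$ of weight $\lambda-\mu$ is an image of
$\zeta_\mu\otimes\xi_\lambda$ as soon as
$F_i^{\lambda(i)+1}v=E_i^{\mu(i)+1}v=0$ for all~$i$, see~\cite[23.3]{Lu}. The
braiding reverses the order of the two vectors. The last claim follows by
Frobenius reciprocity, as $\zeta_{n\lambda_J}\otimes\xi_{n\lambda_J}$ is
obtained from an invariant vector by applying $p_J^{\otimes n}$ to
$\bar V_{n\lambda_J}\subset\bar V_{\lambda_J}^{\otimes n}$. \ep

By an \emph{ergodic action} we mean the algebraic core $A$ of an ergodic action
on a unital C$^*$-algebra, with its coaction $\delta\colon A\to\OO\otimes A$.
Put
$$
\Mor(V,W)=\Big\{t\in A\otimes\Hom(V,W)\ \Big|\
\delta(t_{gf})=\sum_{g',f'}c_{gg'}c_{ff'}^*\otimes t_{g'f'}\Big\},\qquad
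\Mor(V)=\Mor(\C,V).
$$
These spaces are finite dimensional and contain the $G_q$-morphisms. They are
stable under composition, adjoints and $t\mapsto t\otimes1$, and
$\Mor(\C)=\C$. Conversely, every such C$^*$-category comes from a unique ergodic
action~\cite{DY1}. The algebra $A$ is spanned by the entries $a_g$ of the
elements $a\in\Mor(V)$, and those with $\wt g=\mu$ span the weight space
$A_\mu$. The number $\dim\Mor(V_\lambda)$ is the \emph{multiplicity} of
$V_\lambda$.

The partial trace $\Tr_\rho=\iota\otimes\Tr(\rho\,\cdot)$ maps
$\Mor(W\otimes V,W\otimes V)$ into $\Mor(W,W)$. In particular, every unital
$*$-representation of $A$ is injective on $\Mor(V,W)$. A scalar product and a
positive invertible operator $D$ on $\Mor(V)$ are defined by
$$
b^*a=(a,b)1,\qquad \Tr_\rho(ab^*)=(Da,b)1.
$$
The formula $D^{it}(a_g)=(D^{it}a)_g$ defines equivariant $*$-automorphisms of
$A$. The invariant state $\varphi$ has modular group
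$\sigma_t(a_g)=\rho_g^{it}D^{it}(a_g)$, see~\cite[Proposition~2.10]{BDRV}.

\section{Main result}\label{smain}

Let $\Lambda\subset P$ be a subgroup. Put $S=\Hom(P/\Lambda,\C^*)\subset T_\C$,
and let $\s$ be the orthogonal complement of $\Lambda$ in $P\otimes\R$, so
$K_\gamma\in S$ if and only if $\gamma\in\s$. Let $\Theta$ be the involution
equal to $1$ on $\s$ and to $-1$ on $\Lambda$. Let $\psi=e^{2\pi ib}$, where $b$
is a real bilinear form on $P\otimes\R$ that vanishes if one of its arguments
lies in $\s$.

We regard $\psi$ as a unitary dual $2$-cocycle and put
$\Delta_\psi=\psi\Delta(\cdot)\psi^{-1}$. If we multiply the product
$A_\mu\times A_\nu\to A_{\mu+\nu}$ by $\psi(\mu,\nu)$ and the involution on
$A_\mu$ by $\psi(\mu,\mu)$, then $A$ becomes an ergodic action $A^\psi$ of the
twisted quantum group. This is a bijection, and it does not change the spaces
$\Mor(V)$. Put
$$
\theta_\beta=\psi(\cdot,\beta)\psi(\beta,\cdot)^{-1}\in T,\qquad
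\tK_\beta=K_\beta\theta_\beta,\qquad \tK_i=\tK_{\alpha_i},\qquad
\tE_i=E_i\psi(\alpha_i,\cdot)^{-1}.
$$
Then $\Delta_\psi(\tE_i)=\tE_i\otimes1+\tK_i\otimes\tE_i$. If $\alpha_i\in\s$,
then $\tE_i=E_i$ and $\tK_i=K_i$.

Let $X\subset Y\subset\Pi$, and let $w_X$ be the longest element of the Weyl
group of $X$. An involution $\tau$ of $Y$ preserving $X$ and the scalar products
of simple roots defines a \emph{Satake diagram} if
$\alpha_{\tau(k)}=-w_X\alpha_k$ for $k\in X$, and if for $i=\tau(i)\notin X$ the
value of $\alpha_i$ on the sum of the positive coroots of $X$ is even. Assume in
addition that
\begin{equation}\label{edatum}
\Theta\alpha_i=-w_X\alpha_{\tau(i)},\qquad\alpha_i-\Theta\alpha_i\in\Lambda,
\qquad\theta_{\alpha_i}^2\in S\qquad\text{for all }i\in Y.
\end{equation}
Then $\alpha_k\in\s$ for $k\in X$. Let $\B_0\subset\U$ be the Hopf $*$-algebra
generated by $S$ and $U_q\g_X$. For $j\notin X$ the module
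$\ad(U_q\g_X)(\tE_j)$ is irreducible. Let $Z_j$ be a highest weight vector in
it; its weight is $w_X\alpha_j$. Let $\B$ be the algebra generated by $\B_0$ and
$$
B_i=(\tE_i^*+c_iZ_{\tau(i)})(\tK_i^*)^{-1},\qquad i\in Y\setminus X,
$$
where $c_i\in\C^*$. By \eqref{edatum} we have
$\Delta_\psi(\B)\subset\B\otimes\U$. If $\B$ is $*$-invariant, we call it a
\emph{Letzter algebra}.

For $\psi=1$ the generators are, up to the normalization of $c_i$, the elements
$F_i+c_iT_{w_X}(E_{\tau(i)})K_i^{-1}$ defining a quantum symmetric pair in
$U_q\g_Y$~\cite{Le,Ko}. For $*$-invariance see~\cite{DNTY}.

Let $H$ be an irreducible finite dimensional $*$-representation of a Letzter
algebra. The spaces $\Hom_\B(H\otimes V,H\otimes W)$ define an ergodic action of
the twisted quantum group, hence an ergodic action $A(\B,H)$ of $G_q$.

\begin{theorem}\label{thmMain}
For an ergodic action $A$ of $G_q$, $0<q<1$, the following are equivalent:
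\begin{enumerate}
\item[(i)] the function $n\mapsto\sum_{|\lambda|\le n}\dim\Mor(V_\lambda)$ grows
subexponentially;
\item[(ii)] $\dim\Mor(V)\le\dim V$ for all $V$;
\item[(iii)] $A$ has a tracial state;
\item[(iv)] $A\cong A(\B,H)$ for a Letzter algebra $\B$ and an irreducible
finite dimensional $*$-representation $H$ of $\B$.
\end{enumerate}
\end{theorem}

For $Y=\emptyset$ we get the actions induced from noncommutative tori, and for
$X=\Pi$ and semisimple~$G$ the adjoint actions on $\End(V_\lambda)$. For
$G=SU(2)$, $Y=\Pi$ and $X=\emptyset$, the one-dimensional representations give
the nonstandard Podle\'s spheres and the quantum real projective plane.

\smallskip

Three implications are easy. Comparing dimensions we get (iv)$\Rightarrow$(ii),
and (ii)$\Rightarrow$(i) is clear. Assume (i), and let $A_{\le n}$ be the sum of
the spectral subspaces with $|\lambda|\le n$. Then
$A_{\le k}A_{\le n}\subset A_{\le n+k}$, and there are $n_k$ with
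$\dim A_{\le n_k+k}/\dim A_{\le n_k}\to1$. Take the normalized traces of the
compressions of the left multiplication operators to
$A_{\le n_k}\subset L^2(A,\varphi)$. Any cluster point of these states is a
trace, so (iii) holds.

The rest of the paper proves (iii)$\Rightarrow$(iv).

\section{Concentration near the lowest weight}\label{sconc}

Fix an extremal tracial state $\tr$ on $A$. Let $\pi$ be its GNS representation,
so $N=\pi(A)''$ is a finite factor. On an irreducible module let $e_k$ be the
projection onto the sum of the weight spaces at height at most $k$ above the
lowest one. Its rank is bounded in terms of $k$ alone.

\begin{proposition}\label{pconc}
At least one of the following holds:
\begin{enumerate}
\item[(a)] there is $J\subsetneq\Pi$ such that
$1\otimes\Hom_J(V,W)\subset\pi(\Mor(V,W))$ for all $V,W$;
\item[(b)] the multiplicities are bounded, and there are $k$ and $\epsilon>0$
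such that $\|(1\otimes e_k)\pi(a)\|_2\ge\epsilon\|a\|$ for all irreducible $V$
and all $a\in\Mor(V)$.
\end{enumerate}
\end{proposition}

For $f\in\bar V_\lambda$ write $c_f=c_{\zeta_\lambda f}$, and identify
$\bar V_\lambda$ with the space $\OO^+_\lambda$ of these elements. Then
$\OO^+_\lambda\OO^+_\mu=\OO^+_{\lambda+\mu}$. The algebra
$\OO^+=\oplus_\lambda\OO^+_\lambda$ satisfies $\OO=\OO^+(\OO^+)^*$ by
Lemma~\ref{lLevi}.

We recall Soibelman's results, see~\cite[Chapter~3]{KS} and~\cite{NT2}. For a
reduced expression $w=s_{i_1}\dots s_{i_\ell}$ in the Weyl group let
$\pi_w=\pi_{i_1}\otimes\dots\otimes\pi_{i_\ell}$, where $\pi_i$ comes from the
standard representation of $C(SU_{q_i}(2))$ on $\ell^2(\Z_+)$. The restrictions
of the representations $\pi_w$ to $\C[G_q/T]$ are irreducible and pairwise
inequivalent. Every $*$-representation of $\OO$ has the form
$\oplus_w\pi_w\otimes\chi_w$, where $\chi_w$ is a representation of $C(T)$.

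Give the basis vector with index $(n_1,\dots,n_\ell)$ the degree
$\sum_kn_ks_{i_1}\dots s_{i_{k-1}}\alpha_{i_k}\in Q_+$. The graded components
are finite dimensional, and the one of degree zero is spanned by a vector
$\eta_0$. The operator $\pi_w(c_{gf})$ has degree $w(\wt f)-\wt g$. If
$f\in\bar V_\lambda$ is an extremal vector of weight $-w^{-1}\lambda$, then
$\pi_w(c_f)$ is a nonzero scalar on every component.

\begin{lemma}\label{lSoib}
The kernel $\kk_w(\lambda)$ of $\pi_w$ on $\OO_\lambda^+=\bar V_\lambda$ is a
proper subspace stable under $T$ and all $E_i$. The algebra
$\oplus_\lambda\OO^+_\lambda/\kk_w(\lambda)$ is a domain. There is $C>0$ such
that
$$
C^{-1}n^\ell\le\dim\pi_w(\OO^+_{n\varrho})\eta_0\le
\dim\pi_w(\OO^+_{n\varrho})\le Cn^\ell\quad\text{for all }n\ge1.
$$
\end{lemma}

\bp The space $\kk_w(\lambda)$ is the kernel of the iterated coproduct with
values in the domain $\C[L_{\{i_1\}}]\otimes\dots\otimes\C[L_{\{i_\ell\}}]$. So
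it is the orthogonal complement of the Demazure module spanned by the vectors
$E_{i_\ell}^{m_\ell}\dots E_{i_1}^{m_1}\zeta_\lambda$, which is stable under all
$F_i$; compare~\cite[10.1]{Jo}. This gives everything except the first
inequality.

All operators $\pi_w(c_f)$ have degree in $Q_+$. Hence $(\OO^+)^*$ preserves
$\C\eta_0$, and $\pi_w(\OO^+)\eta_0$ contains all graded components. The algebra
$\OO^+$ is generated by the spaces $\OO^+_{\omega_i}$ and the characters of $G$.
Generators of degree zero can be removed from or inserted into a product at the
cost of a nonzero scalar. Therefore $\pi_w(\OO^+_{n\varrho})\eta_0$ contains all
components whose degree has height at most $n$. \ep

\bp[Proof of Proposition~\ref{pconc}] The embedding
$j=(\iota\otimes\pi)\delta\colon A\to\OO\otimes N$ satisfies
$(h\otimes\tr)j=\varphi$, so it defines an isometry of the GNS spaces. Let $v$
be this isometry conjugated by the two modular conjugations. Then
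$\Phi(x)=v^*xv$ is a unital completely positive map into the von Neumann algebra
generated by $A$~\cite{AC}. The isometry $v$ is induced by the homomorphism
$\tilde\jmath=\sigma_{-i/2}\,j\,\sigma_{i/2}$, which is given by
$$
\tilde\jmath(a_g)=\sum_fc_{gf}\otimes\tilde a_f,\qquad
\tilde a_f=\rho_f^{1/2}\pi((D^{-1/2}a)_f).
$$
From this and \eqref{eorth} we get
\begin{equation}\label{ePhi}
\Phi(\tilde\jmath(b)^*x\,\tilde\jmath(b'))=b^*\Phi(x)b'\quad(b,b'\in A),\qquad
\Phi(c_{gf}\otimes y)=\sum_a\tr(\tilde a_f^*y)a_g,
\end{equation}
where $a$ runs through an orthonormal basis of $\Mor(V)$. Note that
$\tilde a_f^*=\pi(\bar a_{\bar f})$ for an antiunitary map $a\mapsto\bar a$ from
$\Mor(V)$ onto $\Mor(\bar V)$.

Let $c=c_f$ for a unit highest weight vector $f\in\bar V_\varrho$. It is a
contraction in the centralizer of $h$, and \eqref{ecomm} gives
\begin{equation}\label{enormal}
c\,c_{gf}=(\rho_g\rho_f)^{1/2}c_{gf}\,c\quad\text{for all weight vectors }f,g.
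\end{equation}
We distinguish two cases according to whether $\Phi(c^*c\otimes1)$ is invertible
in the reduced C$^*$-completion of $A$.

\smallskip
\emph{Case 1: $\Phi(c^*c\otimes1)\ge\kappa^2>0$.} Let $V$ be irreducible. By
\eqref{eorth} and \eqref{enormal},
$$
\|c\,c_{gf}\|_2^2\le\min\{\rho_g^{-1},\rho_f\}/d
\le(\rho_g^{-1}/d)^{1/2}(\rho_f/d)^{1/2}.
$$
The numbers $\rho_f/d$ decay exponentially with the distance of $\wt f$ from the
highest weight, and the numbers $\rho_g^{-1}/d$ with the distance of $\wt g$
from the lowest weight. The weight multiplicities are polynomially bounded in
these distances. All these bounds are uniform in $V$. So for a unit vector
$a\in\Mor(V)$ we have
$$
\kappa\le\Big(\sum_g\varphi(a_g^*\Phi(c^*c\otimes1)a_g)\Big)^{1/2}
=\Big(\sum_g\|(c\otimes1)\tilde\jmath(a_g)\|_2^2\Big)^{1/2}
\le C\sum_f(\rho_f/d)^{1/4}\|\tilde a_f\|_2,
$$
with $C$ independent of $V$. As $\|\tilde a_f\|_2\le1$, there is $k$,
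independent of $V$, such that the weights more than $k$ below the highest one
contribute at most $\kappa/2$. This proves the inequality in (b) for $\bar a$.
Sum its square over an orthonormal basis and use
$\sum_a\pi(a)\pi(a)^*\le1$. We get $\epsilon^2\dim\Mor(V)\le\Tr e_k$, so (b)
holds.

\smallskip
\emph{Case 2: a state vanishes on $\Phi(c^*c\otimes1)$.} Let $(\pi_0,H_0)$ be
its GNS representation. Let $\Upsilon\colon H_0\to\HH$ be the minimal
Stinespring dilation of $\pi_0\Phi$. By \eqref{ePhi}, $N$ acts normally on $\HH$
and $\tilde\jmath(b)\Upsilon=\Upsilon\pi_0(b)$. So $c$ kills a cyclic vector of
$\HH$, and by \eqref{enormal} it acts as zero.

Decompose the representation of $\OO$ on $\HH$ as
$\oplus_w\pi_w\otimes\chi_w$, and let $P_w$ be the corresponding projections.
The factor $N$ acts on the spaces of the representations $\chi_w$. Fix $w$ with
$P_w\ne0$ and consider the weakly closed left $N$-modules
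$$
\LL_w(\lambda)=\{x\in\OO^+_\lambda\otimes N\mid P_wx\Upsilon=0\}
\supset\kk_w(\lambda)\otimes N.
$$
We claim that $\LL_w(\varrho)=\kk_w(\varrho)\otimes N$. Denote by $r_n$ the von
Neumann codimension of $\LL_w(n\varrho)$ in $\OO^+_{n\varrho}\otimes N$. We
estimate it from both sides.

By \eqref{ecomm},
\begin{equation}\label{emove}
c_fc_{ge'}=q^{-(\lambda,\wt g)}\sum_{e,f'}
(\RR^{-1}(e'\otimes f),e\otimes f')\,c_{ge}c_{f'}
\qquad(f\in\bar V_\lambda).
\end{equation}
If $x=\sum_fc_f\otimes y_f\in\LL_w(\lambda)$, then $\LL_w(\lambda)$ also
contains
$$
\sum_gq^{(\lambda,\wt g)}(c_{ge}^*\otimes1)\,x\,\tilde\jmath(a_g)
=\sum_{e',f,f'}(\RR^{-1}(e'\otimes f),e\otimes f')\,
c_{f'}\otimes y_f\tilde a_{e'}.
$$
Order $P$ totally, compatibly with addition and with positivity of roots. Let
$\mu$ be a weight. Take the elements of $\LL_w(\lambda)$ that involve only
weights $\ge\mu$, and consider their components of weight $\mu$. They form a
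left $N$-module. By the last formula this module is stable under right
multiplication by the elements $\tilde a_e$, which span $\pi(A)$. Since $N$ is a
factor, its weak closure is $\lf_\mu\otimes N$ for a subspace $\lf_\mu$ of the
weight space. Put $\lf(\lambda)=\oplus_\mu\lf_\mu$. Then
$$
\dim_N\LL_w(\lambda)=\dim\lf(\lambda),\qquad
\kk_w(\lambda)\subset\lf(\lambda),\qquad
\OO^+_\nu\,\lf(\lambda)\subset\lf(\nu+\lambda).
$$
If the claim fails, then $\lf(\varrho)\ne\kk_w(\varrho)$. The domain property in
Lemma~\ref{lSoib} then gives
$r_n\le\dim\pi_w(\OO^+_{n\varrho})-\dim\pi_w(\OO^+_{(n-1)\varrho})$, and so
\begin{equation}\label{eupper}
r_1+\dots+r_n\le Cn^\ell.
\end{equation}

For the lower bound take $0\ne\Omega\in P_w\Upsilon H_0$. Let $\Omega_0$ be its
first nonzero graded component, where $Q_+$ is ordered by height and then
lexicographically. Passing to leading terms we get
$$
r_n\ge\dim_N(\OO^+_{n\varrho}\otimes N)\Omega
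\ge\dim_N(\OO^+_{n\varrho}\otimes N)\Omega_0 .
$$
By irreducibility there is a homogeneous $b\in\C[G_q/T]$ such that
$b\Omega_0=\eta_0\otimes\eta\ne0$ for some $\eta$. By~\eqref{emove} there are
$b_1,\dots,b_m\in\OO$ with $\OO^+_\lambda b\subset\sum_ib_i\OO^+_\lambda$ for
all $\lambda$. The element $c_f$ acts on $P_w\HH$ as $\pi_w(c_f)$ tensored with
a unitary that depends only on $\wt f$ and commutes with $N$. Different weights
give different degrees. Hence
$$
m\,r_n\ge\dim_N(\OO^+_{n\varrho}\otimes N)(\eta_0\otimes\eta)
=\dim(\pi_w(\OO^+_{n\varrho})\eta_0)\,\dim_NN\eta .
$$
By Lemma~\ref{lSoib} this contradicts \eqref{eupper}. The claim is proved.

Intersecting over $w$ we get
$$
\LL:=\{x\in\OO^+_\varrho\otimes N\mid x\Upsilon=0\}=\kk\otimes N,
$$
where $\kk$ is a proper subspace of $\bar V_\varrho$ stable under $T$ and all
$E_i$. It is nonzero because $c$ acts as zero.

On the other hand, $x=\sum_fc_f\otimes y_f$ lies in $\LL$ if and only if
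$\pi_0\Phi((c_{ge}\otimes y)x)=0$ for all modules $V$, all $e,g\in V$ and all
$y\in N$. By \eqref{ePhi} this means that
$\sum_fy_f\tilde a^*_{e\otimes f}=0$ for all $e$ and all $a$ in certain
subspaces of the spaces $\Mor(V\otimes\bar V_\varrho)$. By Frobenius
reciprocity the matrix $(\tilde a^*_{e\otimes f})_{f,e}$ lies in
$\pi(\Mor(V,V_\varrho))$, up to a rescaling of its columns. Let
$p\in\pi(\Mor(V_\varrho,V_\varrho))$ be the supremum of the range projections of
these matrices. Then $\LL$ consists of the rows $(y_f)_f$ annihilated by $p$.
Therefore $p=1\otimes p_0$, where $p_0\ne0,1$ is the projection onto the
annihilator of $\kk$.

The range of $p_0$ is stable under a Borel subalgebra. So for every $V'$ the
braiding or its inverse maps $p_0V_\varrho\otimes V'$ onto
$V'\otimes p_0V_\varrho$. It follows that $p_0$ is among the $T$-linear maps
$t\colon V\to W$ such that
$1\otimes1\otimes t\in\pi(\Mor(V'\otimes V,V'\otimes W))$ for all $V'$. These
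maps form a tensor $*$-category. By Woronowicz's duality theorem they are the
intertwiners of a quantum subgroup $K$, with $T\subset K\subsetneq G_q$.

Let $J$ be the set of $i$ such that $\pi_i$ factors through $\C[K]$. The counit
is weakly contained in every~$\pi_i$. Hence $\pi_w$ factors through $\C[K]$
exactly when a reduced expression of $w$ involves only elements of $J$. Thus
$\C[K]$ and $\C[L_J]$ have the same irreducible $*$-representations, so $K=L_J$
and (a) holds. \ep

\section{Traces and the maximal torus}\label{strace}

Let $J\subsetneq\Pi$. We say that a sequence of dominant weights $\lambda$
\emph{tends to infinity along~$J$} if $\lambda(i)$ is constant for $i\in J$ and
tends to infinity for $i\notin J$. Fix $\mu=n\lambda_J$. For such $\lambda$ let
$\bar T\colon\bar V_\lambda\to\bar V_\mu\otimes\bar V_{\lambda-\mu}$ be the
isometric morphism with
$\zeta_\lambda\mapsto\zeta_\mu\otimes\zeta_{\lambda-\mu}$. For a
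C$^*$-algebra $\mathfrak A$ and $x\in\mathfrak A\otimes\End(\bar V_\mu)$ put
$$
s(x)=(1\otimes\zeta_\mu^*)x(1\otimes\zeta_\mu)\in\mathfrak A,\qquad
x^\lambda=(1\otimes\bar T^*)(x\otimes1)(1\otimes\bar T)
\in\mathfrak A\otimes\End(\bar V_\lambda).
$$

\begin{lemma}\label{lsymbol}
If $\lambda$ tends to infinity along $J$, then
$\|(1\otimes e_k)(x^\lambda-s(x)\otimes1)\|\to0$ for every $k$.
\end{lemma}

\bp Put $\nu=\lambda-\mu$. The operator $\RR^*\RR$ acts on a component
$\bar V_{\lambda-\gamma}$ of $\bar V_\mu\otimes\bar V_\nu$ by the scalar
$q^{2(\mu,\nu)-2(\gamma,\lambda+\varrho)+(\gamma,\gamma)}$. Here $\mu-\gamma$ is
a weight of $V_\mu$. So if $\gamma\ne0$, then $\gamma$ involves a simple root
outside $J$, and $(\gamma,\lambda)\to\infty$. For a unit vector
$f\in\bar V_\nu$ of weight $-\nu+\beta$ we have
$\|\RR(\zeta_\mu\otimes f)\|=q^{(\mu,\nu)-(\mu,\beta)}$. Hence for fixed $\beta$
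the distance from $\zeta_\mu\otimes f$ to the range of $\bar T$ tends to zero.

The weight spaces $\bar V_\nu(-\nu+\beta)$ and $\bar V_\lambda(-\lambda+\beta)$
eventually have the same dimension. It follows that
$\|(\zeta_\mu\zeta_\mu^*\otimes1)\bar Te_l-\bar Te_l\|\to0$ for every $l$. This
proves the lemma, since $x^\lambda$ changes weights by a bounded amount. \ep

\begin{theorem}\label{thmTrace}
Let $\pi$ be the GNS representation of an extremal tracial state on an ergodic
action $A$ of $G_q$. Then $\pi(A_0)$ is finite dimensional. The $P$-graded
$*$-algebra $\oplus_\mu\pi(A_\mu)$ is a matrix algebra, with homogeneous matrix
units, over a twisted group algebra of a subgroup $\Lambda\subset P$.
\end{theorem}

\bp We first show by induction on $|\Pi|$ that $\pi(A_0)''$ has a minimal
projection. Consider the weights $\lambda$ with $\Mor(\bar V_\lambda)\ne0$. If
their coordinates $\lambda(i)$ are bounded, then only finitely many of them lie
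in $Q$, so $A_0$ is finite dimensional. Assume they are unbounded. We claim that
$\pi(A^{L_J})''$ has a minimal projection for some $J\subsetneq\Pi$.

The algebra $A^{L_J}$ consists of the elements $(1\otimes\eta^*)a$, with
$a\in\Mor(V)$ and $\eta\in V$ invariant under $L_J$. So in case (a) of
Proposition~\ref{pconc} we have $\pi(A^{L_J})=\C1$.

In case (b) choose a sequence of weights $\lambda$ with
$\Mor(\bar V_\lambda)\ne0$ that tends to infinity along some $J$. Put
$$
z_\lambda=\sum_{a,f}\pi(a_f)\otimes\overline{\pi(a_f)}\in N\otimes\bar N,
$$
where $a$ and $f$ run through orthonormal bases of $\Mor(\bar V_\lambda)$ and
$e_k\bar V_\lambda$. The number of terms is bounded, so $\|z_\lambda\|$ is
bounded. Viewed as a Hilbert--Schmidt operator on $L^2(N)$, the element
$z_\lambda$ is positive, has bounded rank, and has trace at least $\epsilon^2$.
Hence $\|z_\lambda\|_2$ is bounded away from zero.

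Let $b\in\pi(A^{L_J})$. By Lemma~\ref{lLevi} and Frobenius reciprocity,
$b=\pi(s(x))$ for some $x\in\Mor(\bar V_\mu,\bar V_\mu)$ with $\mu=n\lambda_J$.
The elements $x^\lambda$ and $(x^*)^\lambda$ act on $\Mor(\bar V_\lambda)$ by
mutually adjoint operators. So Lemma~\ref{lsymbol} gives
$\|(b\otimes1-1\otimes\overline{b^*})z_\lambda\|\to0$. Let $z$ be a weak cluster
point of the elements $z_\lambda z_\lambda^*$. Then $z\ne0$ and
$(b\otimes1)z=(1\otimes\overline{b^*})z$ for all $b$. Thus a nonzero
Hilbert--Schmidt operator on $L^2(N)$ commutes with $\pi(A^{L_J})$. Therefore
$\pi(A^{L_J})''$ has a normal finite dimensional representation, and the claim
follows.

Let $p\in\pi(A^{L_J})''$ be a minimal projection. Take the weak closure of the
image of $A$ in $L^\infty(L_J)\bar\otimes N$ and cut it down by $1\otimes p$.
This is an ergodic action of $L_J$. Its spectral subspaces are finite
dimensional, so its algebraic core $A'$ is the compression of the image of $A$.
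The representation $\eps\otimes\iota$ maps $A'$ onto $p\pi(A)p$, which generates
the factor $pNp$, and maps $A'_0$ onto $p\pi(A_0)p$. By induction
$p\pi(A_0)''p$ has a minimal projection.

Now let $N_\mu$ be the weak closure of $\pi(A_\mu)$, and let $e\in N_0$ be a
minimal projection. Every nonzero element of $N_\mu e$ is a multiple of a
partial isometry from $e$ onto a minimal projection of~$N_0$. The supremum of
these projections commutes with $\pi(A)$, so it equals $1$. They all have trace
$\tr(e)$. Hence $1=\sum_{j=1}^nv_jv_j^*$ with $v_j\in N_{\mu_j}$ and
$v_j^*v_j=e$. Each space $eN_\mu e$ is zero or spanned by a unitary. So all
$N_\mu$ are finite dimensional, and the theorem follows. \ep

\section{The stabilizer}\label{sstab}

Assume that $A$ has a trace, and apply Theorem~\ref{thmTrace}. Every $2$-cocycle
on $\Lambda$ is cohomologous to a bicharacter. So there is $\psi$ as in
Section~\ref{smain} such that the twist of $\oplus_\mu\pi(A_\mu)$ is
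$M_n(\C[\Lambda])$, with matrix units of weights $\mu_j-\mu_k$. The trivial
character of $\Lambda$ gives a representation of $A^\psi$ on $H=\C^n$.

From now on we work with the twisted quantum group and write $\Delta$ for
$\Delta_\psi$. The twist changes structure constants by scalars of modulus one.
So the properties of $\Tr_\rho$ and $D$, the triangularity of $\RR$,
and Lemmas~\ref{lLevi} and~\ref{lsymbol} are unaffected.

Let $I\subset B(H)\otimes\U$ consist of the elements whose actions on the spaces
$H\otimes V$ commute with the images of all $\Mor(V,W)$. For coideals this is
the stabilizer considered in~\cite{DD}. By the bicommutant theorem,
\begin{equation}\label{ebicom}
\Mor(V,W)=\Hom_I(H\otimes V,H\otimes W).
\end{equation}
Write $\Delta$ also for $\iota\otimes\Delta$, and put
$I_J=I\cap(B(H)\otimes\U_J)$. An element of $I_\emptyset$ is a family of
matrices $x_\mu$, $\mu\in P$, such that $x_{\mu+\nu}a=ax_\mu$ on $H$ for
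$a\in A_\nu$. This means that
$x_\mu=\operatorname{diag}(\phi(\mu-\mu_j))_j$ for a function $\phi$ on
$P/\Lambda$. Thus:
\begin{itemize}
\item $I$ is a closed unital $*$-subalgebra of $B(H)\otimes\U$ with
$\Delta(I)\subset I\hot\U$;
\item $I_\emptyset$ is the closed span of the elements
$u_t=\operatorname{diag}(t(\mu_j)^{-1})_j\otimes t$, $t\in S$.
\end{itemize}
We call any algebra with these two properties a \emph{stabilizer}, and from now
on $I$ is an arbitrary one. Then $I_J$ is a stabilizer for $L_J$. Note that
\begin{equation}\label{egroup}
\{x\in I\mid\Delta(x)=x\otimes t\}=\C u_t\ \text{ if }t\in S,\quad
\text{and this space is zero if }t\in T_\C\setminus S.
\end{equation}

The algebra $I$ is a product of matrix algebras. By an $I$-module we mean a
submodule of some $H\otimes V$. For $a\in\OO$ put
$x\cdot a=(\iota\otimes a)\Delta(x)$, so that $(x\cdot a)\cdot b=x\cdot ba$.

\begin{lemma}\label{lstab}
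Let $\XX$ and $\YY$ be nonzero $I$-modules.
\begin{enumerate}
\item[(i)] $\YY$ embeds into $\XX\otimes V$ for some $V$. If $\eta$ generates
$\XX$, then $\eta\otimes V$ generates $\XX\otimes V$.
\item[(ii)] The entries of the $I$-linear maps $\XX\to\XX\otimes V$, for all
$V$, span $B(\XX)$.
\item[(iii)] A nonzero closed left ideal of $I$ stable under $\OO$ equals $I$.
\item[(iv)] Every $I_J$-linear map $\XX\to\YY$ has the form
$(1\otimes\eta^*)t$, where $t\in\Hom_I(\XX,\YY\otimes V)$ and $\eta\in V$ is
$L_J$-invariant. If $\XX=\YY$, it equals $s(x)$ for some
$x\in\End_I(\YY\otimes\bar V_{n\lambda_J})$.
\end{enumerate}
\end{lemma}

\bp (i) By Frobenius reciprocity the central support $z$ of all the modules
$\XX\otimes V$ satisfies $\Delta(z)=z\otimes1$. So $z=1$ by \eqref{egroup}. If a
projection $p\in\End_I(\XX\otimes V)$ kills $\eta\otimes V$, then
$\Tr_\rho(p)\eta=0$, so $p=0$.

(ii) The entries span a unital $*$-algebra. If $y$ commutes with it, then by (i)
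and the bicommutant theorem the operators $y\otimes1$ on the spaces
$\XX\otimes V$ come from an element $x\in I$ with $\Delta(x)=x\otimes1$. So $y$
is a scalar.

(iii) The ideal is $Ip$ for a projection $p$ with $\Delta(p)\le p\otimes1$. For
$t\in\Hom_I(\XX\otimes V,\XX)$ we get
$pt((1-p)\otimes1)=t\Delta(p)((1-p)\otimes1)=0$. By (ii), $p$ acts as $0$ or $1$
on every module $\XX$. Hence $p=1$.

(iv) The maps of this form constitute a $*$-category. It contains the $I$-linear
maps and $1_H\otimes\Hom_J(V,W)$. Its commutant therefore lies in $I_J$, and the
bicommutant theorem applies. The last claim follows from Lemma~\ref{lLevi}. \ep

Fix $J\subset\Pi$ and write $\m=\m_J$. The \emph{degree} of $\beta\in Q$ is the
sum of its coefficients at the roots $\alpha_j$, $j\notin J$. The degree of
$c_{gf}$ is that of $\wt g-\wt f$. An element of $\U$ that vanishes on the ideal
generated by the matrix coefficients of nonzero degree commutes with all
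$1\otimes p_J\otimes1$, so it lies in $\U_J$. Hence these coefficients generate
$\m$ as an ideal, and then also as a right ideal.

Let $U^+$ be the algebra generated by the elements $\tE_i$, and put
$U^-=(U^+)^*$. For $j\notin J$ put $\n_j=\ad(U^+\cap\U_J)(\tE_j)$. By the Serre
relations this is a finite dimensional module with lowest weight $\alpha_j$ for
the adjoint action of $L_J$, so it is irreducible. Put
$\n=\oplus_{j\notin J}(\n_j\oplus\n_j^*)$, where $*$ is the involution.

\begin{lemma}\label{lfirst}
An element $x\in\U$ satisfies $\Delta(x)-x\otimes1\in\U_J\hot\U$ if and only if
$x\in\n+\U_J$.
\end{lemma}

\bp The condition holds for $\tE_j$, and it is preserved by the involution and
by $\ad\tE_k$, $k\in J$. Conversely, it passes to weight components, so assume
$x$ is homogeneous. If its degree is zero, then $x(ab)=x(a)\eps(b)=0$ for $a$ of
nonzero degree, so $x\in\U_J$. Otherwise, taking the adjoint if necessary, we
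may assume that $x$ has weight $-\beta$ of negative degree. Then the second leg
of $\Delta(x)-x\otimes1$ has negative degree, so
$$
\Delta(x)(v\otimes\zeta_\mu)=xv\otimes\zeta_\mu,\qquad
(1\otimes\xi_\mu^*)\Delta(x)(v\otimes\xi_\mu)=xv.
$$
The same identities hold for all $y\in U^-_{-\beta}$. By the second one, the
nonempty finite dimensional affine spaces
$\{y\in U^-_{-\beta}\mid y\xi_\lambda=x\xi_\lambda\}$ decrease as $\lambda$
grows. So they have a common point~$y$. By the first identity and
Lemma~\ref{lLevi}, $x=y$.

Thus $u=x^*\in U^+$. If $u\ne0$, then $\Delta(u)$ has a nonzero term whose
second leg is some $\tE_k$, by nondegeneracy of the Drinfeld
pairing~\cite[8.30]{Ja}. Its first leg has degree zero, so $u$ has degree one.
Hence $u=\sum_mu_my_m$ with $u_m\in\n_j$ and $y_m\in U^+\cap\U_J$. The part of
$\Delta(u)$ with first leg of degree one is
$\sum_m(u_m\otimes1)\Delta(y_m)=u\otimes1$. Apply the antipode to the second leg
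and multiply. We get $u=\sum_m\eps(y_m)u_m\in\n_j$. \ep

The next result says that a stabilizer not contained in $L_J$ has a tangent
direction transversal to~$L_J$. For $q=1$ this fails for finite subgroups.

\begin{proposition}\label{ptangent}
If $I\ne I_J$, then there are $x\in I$ and $t\in T_\C$ such that
$$
\Delta(x)=x\otimes t+C_0+C_1,\qquad C_0\in I_J\hot\U_J,\qquad
0\ne C_1\in I_J\otimes\n t.
$$
\end{proposition}

\bp Put $I'=\{x\in I\mid x\cdot\m^2=0\}$. We first show that $I'\ne I_J$. Assume
the contrary.

The space $M$ of continuous functionals on $I$ is a quotient of the right
$\OO$-module $B(H)^*\otimes\OO$, and our assumption says that
$M\m=M\m^2\ne M$. The algebra $\OO$ is noetherian, being finitely generated with
triangular relations \eqref{ecomm}, see~\cite[I.8.17--18]{BG}. So $\m$ is
generated by the coefficients of nonzero degree of a single module. Order those
of positive degree by decreasing height of $\wt g-\wt f$, and those of negative
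degree by increasing height. By \eqref{ecomm}, each of them commutes with every
matrix coefficient of weight vectors up to a scalar, modulo the ideal generated
by the preceding ones. These scalars define automorphisms of $\OO$. Hence
Lemma~\ref{lAR} provides $0\ne v\in M$ with $v\m=0$.

Call a pair $(\XX,\eta)$ \emph{special} if $\eta\ne0$ generates the $I$-module
$\XX$, and for all $V$ and $p\in\End_J(V)$ there is
$Q_p\in\End_I(\XX\otimes V)$ with $Q_p(\eta\otimes f)=\eta\otimes pf$ for
$f\in V$. Write $v=(\cdot\,\eta,\eta')$, where both $\eta$ and $\eta'$ generate
$\XX$. As $(v\otimes\iota)\Delta(I)\subset\U_J$, we have
$$
(x(\eta\otimes pf),\eta'\otimes g)=(x(\eta\otimes f),\eta'\otimes p^*g)
\quad\text{for }x\in I.
$$
Together with Lemma~\ref{lstab}(i) this shows that $(\XX,\eta)$ is special.

Now take a special pair with $\dim\XX$ minimal. Let $V=\bar V_{\lambda_J}$,
$\zeta=\zeta_{\lambda_J}$ and $Q=Q_{p_J}$. The range of the idempotent $Q$,
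with the vector $\eta\otimes\zeta$, is again special. So
$\operatorname{rank}Q\ge\dim\XX$.

The positive functional $\omega=(\Tr_\rho(\cdot)\eta,\eta)$ on
$\End_I(\XX\otimes V)$ is faithful, and $\omega(yQ)=\omega(Q^*y)$ for all $y$.
So its density $k$ satisfies $Qk=kQ^*$, and $Q'=k^{-1/2}Qk^{1/2}$ is an
orthogonal projection. We have $\Tr_\rho(Q)=\rho_\zeta1$, as one sees by
evaluating on $\eta$. The map $\Tr_\rho$ is a multiple of an $\omega$-preserving
conditional expectation, so it commutes with the modular group. Hence
$\Tr_\rho(Q')=\rho_\zeta1$, and
$$
\Tr((1\otimes\rho)Q')=\rho_\zeta\dim\XX\le\rho_\zeta\Tr Q'.
$$
But $\rho_\zeta$ is the smallest eigenvalue of $\rho$, and it is simple.
Therefore $Q'=1\otimes p_J$, so $\XX\otimes\zeta$ is a submodule. Applying the
braiding we see that $\XX\otimes W\otimes\zeta$ is a submodule for every $W$. By
Lemma~\ref{lstab}(i), $1\otimes p_J$ is $I$-linear on $\YY\otimes V$ for all
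$\YY$. Then $I=I_J$ by Lemma~\ref{lLevi}, a contradiction.

\smallskip
So $I'\ne I_J$. The space $\Gamma=\m/\m^2$ is a left covariant bimodule over
$\OO/\m$. By the structure theorem for such bimodules~\cite{Wo}, it is freely
generated on either side by its space $\Gamma_0$ of left invariant elements.
Moreover $\gamma b=\sum b_{(1)}(\gamma\triangleleft b_{(2)})$ for
$\gamma\in\Gamma_0$, where $\triangleleft$ is the right adjoint action. By
Lemma~\ref{lfirst}, the dual of $\Gamma_0\cong\Gamma/\Gamma\ker\eps$ is $\n$.
The coproduct of $\n$ is triangular with respect to weights, with elements of
$T_\C$ on the diagonal. So $\Gamma_0$ has a basis $\gamma_1,\dots,\gamma_m$ such
that
$$
\gamma_k\triangleleft b\in b(t_k)\gamma_k+\sum_{l>k}\C\gamma_l,\qquad
t_k\in T_\C .
$$
Put $I^k=\{x\in I'\mid x\cdot\gamma_l=0\text{ for }l>k\}$. These spaces are
stable under $\OO$, and $I^0=I_J$, $I^m=I'$. Take the least $k$ with
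$I^k\ne I_J$, and put $t=t_k$.

The map $I^k\to I_J$, $x\mapsto x\cdot\gamma_k$, has kernel $I_J$. It is left
$I_J$-linear because $\gamma_k$ is left invariant, and
$(x\cdot b)\cdot\gamma_k=\sum b_{(2)}(t)\,(x\cdot\gamma_k)\cdot b_{(1)}$. Its
image is closed, as is the image of any transpose of a linear map. By
Lemma~\ref{lstab}(iii) applied to $I_J$, there is $x\in I^k$ with
$x\cdot\gamma_k=1$. Then $x\notin I_J$ and $x\cdot b-b(t)x\in I_J$ for all
$b\in\OO$. In particular $x\cdot ab=b(t)\,x\cdot a$ for $a\in\m$. So
Lemma~\ref{lfirst} shows that the second leg of $\Delta(x)$ lies in
$\n t+\U_J$. \ep

\section{The Satake diagram}\label{ssatake}

Let $U^\circ$ be the span of the elements of nonzero weight in $U^+$ and in
$U^-$. Call $x\in I$ \emph{elementary} if
$\Delta(x)-x\otimes t\in I\otimes U^\circ t$ for some $t\in T_\C$.

\begin{proposition}\label{pSatake}
There are a Letzter algebra $\B$, with the given $\Lambda$ and $\psi$, and a
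unital $*$-homomorphism $\B\to I$ commuting with $\Delta$ whose image contains
all elementary elements.
\end{proposition}

\bp \emph{Step 1: the set $X$.} Let $X$ be the set of $k\in\Pi$ for which there
is $x_k\in I$ with
$$
\Delta(x_k)=x_k\otimes\tK_k^{-1}+1\otimes\tE_k\tK_k^{-1}.
$$
We have $\tE_k\tE_k^*-q_k^{-2}\tE_k^*\tE_k=(K_k^2-1)/(q_k-q_k^{-1})$. A direct
computation then shows that
$$
y_k=q_k^{-4}x_kx_k^*-q_k^{-2}x_k^*x_k+(q_k^{-1}-q_k)^{-1}
$$
satisfies $\Delta(y_k)=y_k\otimes K_k^{-2}$. The trace of $y_k$ on $H$ is
strictly positive. By \eqref{egroup}, $\alpha_k\in\s$ and $y_k$ is a positive
multiple of $u_{K_k}^{-2}$. In particular $\tE_k=E_k$ and $\tK_k=K_k$.

Multiply $t\mapsto u_t$ by a suitable positive character of $|t|$, so that
$y_k=(q_k^{-1}-q_k)^{-1}u_{K_k}^{-2}$ for all $k\in X$. Add a multiple of
$u_{K_k}^{-1}$ to $x_k$ so that it has weight $\alpha_k$ under conjugation by
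the~$u_t$; this adjustment is to be made before $y_k$ is formed. Then
$t\mapsto u_t$, $E_kK_k^{-1}\mapsto x_k$ defines a $*$-homomorphism
$\B_0\to I$. Indeed, the relation between $E_k$ and $F_k$ is the formula for
$y_k$. The Serre relations and the relations $[E_k,F_l]=0$, $k\ne l$, are skew
primitive. So in $I$ they give elements $r$ with $\Delta(r)=r\otimes t$ and of
nonzero weight, and these vanish by \eqref{egroup}.

The homomorphism commutes with $\Delta$. It is injective, since a nonzero
subcomodule of $\B_0$ contains an element of $S$. We identify $\B_0$ with its
image.

\smallskip
\emph{Step 2: the generators.} Define $\n$ using $J=X$. For $t\in T_\C$ let
$\ZZ_t$ be the space of $z\in\n$ for which there is $x\in I$ with
\begin{equation}\label{ereal}
\Delta(x)-x\otimes t=\Delta(zt)-zt\otimes t\in\B_0\otimes\U .
\end{equation}
This space depends only on $tS$. Taking adjoints we see that
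$z\mapsto(\Ad t^*)(z^*)$ maps $\ZZ_t$ to $\ZZ_{t^*}$.

The space $\ZZ_t$ is stable under $\ad\B_0$. To see this, glue the bimodules $I$
and $\U$ along $\B_0$. Then \eqref{ereal} says that $r=x-zt$ satisfies
$\Delta(r)=r\otimes t$. For $y\in\B_0$ the element
$\sum y_{(1)}\,r\,t^{-1}\hat S(y_{(2)})t$, where $\hat S$ is the antipode, has
the same property, and its $\U$-part is $-(\ad y)(z)t$.

Suppose $z\in\ZZ_t$ has a nonzero component in $\n_j$. The terms of maximal
height in \eqref{ereal} show that $\tK_jt\in S$. Similarly, a nonzero component
in $\n_i^*$ gives $\tK_i^*t\in S$. So if $\n_j$ and $\n_{j'}$ both occur, then
$\alpha_j-\alpha_{j'}\in\s$. Let $\gamma$ be the component of this vector
orthogonal to the roots of $X$. Then $K_\gamma\in S$ acts on $\n_j$ and
$\n_{j'}$ by different scalars. The same applies to the spaces $\n_i^*$. Hence
$\ZZ_t$ is spanned by its intersections with the spaces $\n_i^*\oplus\n_j$.

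If $\ZZ_t$ met $\oplus_j\n_j$, it would contain some $\tE_j$ by irreducibility,
and then $j\in X$. This is impossible. Taking adjoints, $\ZZ_t$ does not meet
$\oplus_i\n_i^*$ either. So a nonzero intersection
$\ZZ_t\cap(\n_i^*\oplus\n_j)$ is the graph of an isomorphism of $\B_0$-modules.
It is generated by a vector $\tE_i^*+c_iZ_j$ with $c_i\ne0$. In this situation
$$
\alpha_i+w_X\alpha_j\in\Lambda\qquad\text{and}\qquad
K_{\alpha_j-\alpha_i}\theta_{\alpha_i}\theta_{\alpha_j}
=\tK_j(\tK_i^*)^{-1}\in S.
$$
Thus $w_X\alpha_j-\alpha_i\in\s$. It follows that
$\Theta\alpha_i=-w_X\alpha_j$, $\theta_{\alpha_j}=\theta_{\alpha_i}$ and
$\theta_{\alpha_i}^2\in S$. In particular $i$ determines $j$, $c_i$ and $tS$,
and $t\notin S$.

Let $Y$ consist of $X$ and all such $i$. By taking adjoints we see that
$j\in Y$. The isometric involution $-w_X\Theta$ therefore permutes the simple
roots of $Y$. This defines $\tau$, and \eqref{edatum} holds.

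\smallskip
\emph{Step 3: the parity condition.} Let $i=\tau(i)\notin X$ and
$t=(\tK_i^*)^{-1}$. Then $\kappa(z)=(\Ad t^*)(z^*)$ is an antilinear involution
of the irreducible $U_q\g_X$-module $\ZZ_t\cap(\n_i^*\oplus\n_i)$. As
$\hat S(E_k)^*=-F_k$, conjugation by $\kappa$ interchanges $E_k$ and $F_k$ up to
negative scalars.

Let $z$ be a highest weight vector. A reduced expression of $w_X$ gives a lowest
weight vector $z'=F_{k_1}^{n_1}\dots F_{k_l}^{n_l}z$, and $\kappa z=az'$ for a
scalar $a$. Since the lowest weight is opposite to the highest one, the reversed
expression gives the reversed monomial. By the quantum Verma
identities~\cite[39.3.7]{Lu}, $z'=F_{k_l}^{n_l}\dots F_{k_1}^{n_1}z$. Hence
$E_{k_1}^{n_1}\dots E_{k_l}^{n_l}z'$ is a positive multiple of $z$. Therefore
$z=\kappa^2z$ is a positive multiple of $(-1)^{n_1+\dots+n_l}z$. The number
$n_1+\dots+n_l$ is the value of $-\alpha_i$ on the sum of the positive coroots
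of $X$. So we have a Satake diagram.

\smallskip
\emph{Step 4: the homomorphism.} Define $\B$ using the numbers $c_i$. By Step~2
it contains all the spaces $\ZZ_tt$ and is generated by them and $\B_0$. So it
is $*$-invariant.

Let $\mathcal F$ be the algebra freely generated by $\B_0$ and symbols $b_i$,
with the coaction given by the formula for $\Delta(B_i)$. It maps equivariantly
onto $\B$, and into $I$ by \eqref{ereal}. The kernel of $\mathcal F\to\B$ embeds
into $\mathcal F/\B_0$. Filter this comodule by the number of symbols. We see
that its composition factors are given by group-like elements in
$(\tK_{i_1}^*\dots\tK_{i_m}^*)^{-1}S$ with $m\ge1$. None of these is in $S$,
because $\Theta$ maps $\alpha_{i_1}+\dots+\alpha_{i_m}$ to a sum of negative
roots. By \eqref{egroup} the kernel has zero image in $I$.

We obtain an equivariant homomorphism $\B\to I$. It maps $zt$ to the unique
solution $x$ of~\eqref{ereal}, so it respects the involution.

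\smallskip
\emph{Step 5: elementary elements.} Let $x$ be elementary and
$C=\Delta(x)-x\otimes t$. We show that $x$ is the sum of an element of $\B_0$
and the image of an element of $\ZZ_tt$. If $C$ involves only $U^+$ or only
$U^-$, then $x\in\B_0$ by Step~2.

We use induction on the largest height occurring in $C$. The case $C=0$ is
\eqref{egroup}. By coassociativity the first legs of $C$ are elementary, have
smaller height, and involve only one of~$U^\pm$. So $C\in\B_0\otimes\U$. Define
$z\in U^\circ$ by $zt=(\eps\otimes\iota)(C)$. Coassociativity gives
$C=\Delta(zt)-zt\otimes t$. By Lemma~\ref{lfirst}, $z=z_0+z_1$ with
$z_0\in U_q\g_X$ and $z_1\in\n$. If $z_0\ne0$, its terms of maximal height show
that $t\in S$. Thus $z_0t\in\B_0$, and $x-z_0t$ satisfies \eqref{ereal} for
$z_1$. \ep

\section{Proof of the main theorem}\label{sproof}

\begin{proposition}\label{pdense}
For every stabilizer $I$, the image of $\B$ is dense in $I$.
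\end{proposition}

\bp Let $\bar\B$ be the closure of the image. It is a stabilizer, and it is the
closed algebra generated by the elementary elements. We use induction on
$|\Pi|$, the case $\Pi=\emptyset$ being trivial. The induction hypothesis gives
$I_J\subset\bar\B$ for all $J\subsetneq\Pi$.

\smallskip
\emph{Case 1: $Y\ne\Pi$.} Then $\bar\B=I_Y$. Assume $I\ne I_Y$, and take
$x,t,C_0,C_1$ from Proposition~\ref{ptangent} with $J=Y$. We will construct an
elementary element outside $I_Y$, which is a contradiction.

Let $\pm\beta$, $\beta\in Q_+$, be a weight of maximal height in the second leg
of $C_1$. By coassociativity and \eqref{egroup}, one of $\tK_\beta t$ and
$\tK_\beta^*t$ lies in $S$. Let $\mathfrak z$ be the orthogonal complement of
the roots of $Y$. It is stable under $\Theta$, and the projection $\bar\beta$ of
$\beta$ to $\mathfrak z$ is nonzero.

Suppose $(\gamma,\beta)\ne0$ for some $\gamma\in\s\cap\mathfrak z$. The element
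$u=u_{K_\gamma}$ is central in $I_Y$, and $K_\gamma$ is central in $\U_Y$. So
$uxu^{-1}-x$ is elementary and not in $I_Y$.

Otherwise $\bar\beta\perp\s$, so some positive multiple $\mu$ of $\bar\beta$
lies in $2\Lambda$. Let $a\in\OO$ be an element of degree zero that restricts to
the one-dimensional representation of $L_Y$ of weight $\mu$. By~\eqref{edatum},
$\tK_i(\mu)=1$ for $i\in Y$. Hence $a$ is central modulo $\m_Y$, and the
automorphism $y\mapsto y\cdot a$ of $I_Y$ is trivial, as it fixes the generators
of $\B$. On the other hand $|t(\mu)|=q^{-(\beta,\mu)}\ne1$.

We have $x\cdot a=t(\mu)x+y$ with $y\in I_Y$. Adding $y/(t(\mu)-1)$ to $x$, we
may assume that $y=0$. Let $b\in\OO$ have degree zero. Then $ab-ba$ is an
element of $\m_Y$ of degree zero, so $x\cdot(ab-ba)=0$. Hence the element
$y'=x\cdot b-b(t)x\in I_Y$ satisfies $y'=y'\cdot a=t(\mu)y'$, and so $y'=0$.
This means that $C_0=0$, that is, $x$ is elementary.

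\smallskip
In the remaining cases $Y=\Pi$. By the bicommutant theorem it suffices to show
that every $p\in\End_{\bar\B}(\YY)$ is $I$-linear, for every $I$-module $\YY$.
For any $J\subsetneq\Pi$, Lemma~\ref{lstab}(iv) gives $\mu=n\lambda_J$ and
$x\in\End_I(\YY\otimes\bar V_\mu)$ with $s(x)=p$. Then $b=x-p\otimes1$ is
$\bar\B$-linear and $s(b)=0$.

\smallskip
\emph{Case 2: $X=\Pi$.} Take $J=\emptyset$. The subspace $\YY\otimes\zeta_\mu$
is stable under all $E_k^*$, and it generates $\YY\otimes\bar V_\mu$ under the
$E_k$. Since $b$ commutes with $U_q\g$, the equality $s(b)=0$ forces $b=0$. So
$p\otimes1$ is $I$-linear, and by taking $\Tr_\rho$ so is $p$.

\smallskip
\emph{Case 3: $X\ne Y=\Pi$.} For $i\notin X$ the group $\Lambda$ contains all
multiples $\nu$ of the nonzero element $\alpha_i-\Theta\alpha_i$ of $Q$. If
$g\in V$ has weight $\nu$, then $1\otimes g\colon H\to H\otimes V$ is
$I_\emptyset$-linear. By Lemma~\ref{lstab}(iv), $\nu$ is a weight of some
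$\bar V_\lambda$ with $\Hom_I(H,H\otimes\bar V_\lambda)\ne0$. So there is a
sequence of such $\lambda$ tending to infinity along some $J\subsetneq\Pi$. We
define $b$ using this $J$.

Let $\XX$ be a $\bar\B$-module. On
$\Hom_{\bar\B}(\XX,\YY\otimes\bar V_\lambda)$ consider the norm
$\|u\|_\rho=(\Tr\Tr_\rho(uu^*))^{1/2}$. We claim that, uniformly in $u$,
\begin{equation}\label{esmall}
\|b^\lambda u\|_\rho\le o(1)\|u\|_\rho .
\end{equation}

We may assume that $\XX$ is irreducible. Let $A'$ be the ergodic action of the
twisted quantum group defined by the spaces
$\Mor'(V,W)=\Hom_{\bar\B}(\XX\otimes V,\XX\otimes W)$. It acts irreducibly on
$\XX$ by Lemma~\ref{lstab}(ii). The direct sum of the images of its weight
spaces is a graded algebra with a trace and with finite dimensional part of
weight zero. It has no proper nonzero graded ideals, since such an ideal would
be generated by a central projection. Untwist this algebra and take an extremal
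trace on it. Its GNS representation is then isometric on every weight space.

Apply Proposition~\ref{pconc} to this trace. Alternative (a) would imply that
$\B$ acts on the modules $\XX\otimes V$ through $B(\XX)\otimes\U_{J'}$ with
$J'\ne\Pi$. This is false, because $Y=\Pi$. So (b) holds.

Embed $\YY$ into $\XX\otimes W$ as a $\bar\B$-module, and extend $b$ by zero.
Apply (b) to the irreducible components of $W\otimes\bar V_\lambda$. We get
constants $C$ and $l$, independent of $\lambda$, such that
$$
\|u\|\le C\|(1\otimes1\otimes e_l)u\|\quad\text{for }
u\in\Mor'(W\otimes\bar V_\lambda).
$$
By Lemma~\ref{lsymbol}, the norm of $b^\lambda$ as an operator on
$\Mor'(W\otimes\bar V_\lambda)$ tends to zero. The same is true for the
unitarily conjugate operators $(D^{it}b)^\lambda$. The element $b$ lies in a
finite dimensional space on which $D$ is diagonalizable, so $D^{1/2}b$ is a
finite linear combination of the elements $D^{it}b$. Hence the operator
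$(D^{1/2}b)^\lambda=D^{1/2}b^\lambda D^{-1/2}$ also tends to zero in norm. As
$\|u\|_\rho^2=\dim\XX\,\|D^{1/2}u\|^2$, this proves \eqref{esmall}.

Now let $e\in\End_I(\YY)$ be a minimal projection, and embed $H$ into
$e\YY\otimes\bar W$ for some $W$. Using the braiding and Frobenius reciprocity,
we get nonzero $I$-linear maps
$u_\lambda\colon H\otimes W\to e\YY\otimes\bar V_\lambda$. Normalize them so
that $\Tr_\rho(u_\lambda u_\lambda^*)=e$. By \eqref{esmall} and the
Cauchy--Schwarz inequality,
$$
\Tr_\rho(x^\lambda u_\lambda u_\lambda^*)
=pe+\Tr_\rho(b^\lambda u_\lambda u_\lambda^*)\to pe .
$$
The left hand side is $I$-linear. So $pe$ is $I$-linear for every $e$, and hence
so is $p$. \ep

\bp[Proof of Theorem~\ref{thmMain}] Only (iii)$\Rightarrow$(iv) remains. Let $I$
be the stabilizer constructed from $A$ in Section~\ref{sstab}, and let $\B$ be
given by Proposition~\ref{pSatake}. Then $H$ is a $*$-representation of $\B$,
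and $\B$ acts on $H\otimes V$ through the coproduct. By \eqref{ebicom} and
Proposition~\ref{pdense}, the spaces $\Mor(V,W)$ of $A^\psi$ are
$\Hom_\B(H\otimes V,H\otimes W)$. Taking $V=W=\C$ we see that $H$ is
irreducible. Thus $A\cong A(\B,H)$. \ep

\section{Actions on finite factors}\label{sfactor}

Tori act ergodically on the hyperfinite II$_1$ factor. The question whether
semisimple groups can do so goes back to~\cite{HLS} and motivated~\cite{Wa}. For
$q$-deformations Theorem~\ref{thmTrace} gives the answer. Note that the trace is
not assumed to be invariant.

\begin{corollary}
Let $G$ be semisimple and $0<q<1$. If $G_q$ acts ergodically on a finite factor,
or on a simple unital C$^*$-algebra with a tracial state, then this algebra is
finite dimensional.
\end{corollary}

\bp In both cases the algebraic core $A$ has a faithful extremal trace. By
Theorem~\ref{thmTrace} all weight spaces $A_\mu$ are finite dimensional. Every
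irreducible module has a weight that is zero or minuscule, and there are
finitely many such weights. So the sum of all multiplicities is finite. \ep

\appendix

\section{}

The first half of the following proof is the usual argument for the Artin--Rees
property of polycentral ideals, see~\cite[4.2]{MR}.

\begin{lemma}\label{lAR}
Let $R$ be a right noetherian ring and $\m=(c_1,\dots,c_n)$ an ideal. Assume
there are automorphisms $\sigma_k$ of $R$, preserving all the ideals
$(c_1,\dots,c_l)$, such that $bc_k\equiv c_k\sigma_k(b)$ modulo
$(c_1,\dots,c_{k-1})$ for all $b\in R$. If $M$ is a finitely generated right
module with $M\m^2=M\m\ne M$, then $M$ contains a nonzero vector killed by $\m$.
\end{lemma}

\bp All modules below are finitely generated. On a module killed by
$c_1,\dots,c_{k-1}$ the map $\phi(v)=vc_k$ is $\sigma_k$-semilinear. We prove
two claims by downward induction on $k$ for such modules. Both are trivial for
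$k=n+1$.

The first claim is that if an essential submodule of $M$ is killed by a power of
$\m$, then so is~$M$. For large $l$ the submodule $\phi^l(M)$ meets
$\ker\phi^l$ trivially, while $\ker\phi^l$ contains the essential submodule. So
$\phi^l=0$. By induction $\ker\phi$ is killed by a power of $\m$. Each quotient
$\ker\phi^{j+1}/\ker\phi^j$ embeds semilinearly into $\ker\phi$, and the claim
follows.

Let $M_0\subset M$ be a submodule and $l\ge1$. Apply the claim to the quotient
of $M$ by a submodule maximal among those that meet $M_0$ in $M_0\m^l$. We get
$M\m^j\cap M_0\subset M_0\m^l$ for large $j$. Call $M$ stable if the sequence
$M\m^j$ is eventually constant, and denote its limit by $M^\infty$. We conclude
that a submodule $M_0$ of a stable module is stable, with
$M_0^\infty=M_0\cap M^\infty$.

The second claim, which implies the lemma, is that a stable module without
nonzero vectors killed by $\m$ satisfies $M=M^\infty$. By induction
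$\ker\phi\subset M^\infty$. If $\phi(v)\in M^\infty$, then
$\phi(v)\in\phi(M)^\infty=\phi(M^\infty)$, so $v\in M^\infty$. Since
$\phi^l(M)\subset M^\infty$ for large $l$, we get $M=M^\infty$. \ep

\end{document}
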